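\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsfonts,amssymb,amsthm,amsmath,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{conjintro}[thmintro]{Conjecture}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\setlist[enumerate]{label=\roman*)}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbb{F}_2}

\title[Inequalities for $\gamma$-vectors of flag homology spheres]{The Frankl--F\"uredi--Kalai inequalities for $\gamma$-vectors of flag homology spheres, up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
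Nevo and Petersen conjectured that the $\gamma$-vector of a flag homology sphere satisfies the Kruskal--Katona inequalities, and even those of Frankl, F\"uredi and Kalai.
We prove the latter up to an additive constant, for all flag homology $(d-1)$-spheres over $\F$: if the $\gamma$-polynomial has degree $r$, then
\[
 \gamma_k=\binom rk x_k^k\quad\text{with}\quad x_k>0\quad\text{and}\quad x_{k+1}\le x_k+C,
\]
where $C$ depends only on $d$.
Consequently, in each dimension, the Kruskal--Katona inequalities hold with at most finitely many exceptional pairs $(\gamma_k,\gamma_{k+1})$.

We also show that, to first order, the $\gamma$-vectors of flag homology spheres, the $\gamma$-vectors of flag polytopes and the $f$-vectors of flag complexes are the same.
\end{abstract}

\maketitle

\section{Introduction}

The $g$-theorem restricts the face numbers of a simplicial polytope in two ways: the entries of the $g$-vector are nonnegative, and each entry is bounded by an explicit nonlinear function of the preceding one.
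For flag spheres, the first restriction has a counterpart in Gal's conjecture that the $\gamma$-vector is nonnegative \cite{Gal}, which refines the Charney--Davis conjecture \cite{CD}.
This article is about the counterpart of the second one.

\begin{conjintro}[Nevo--Petersen \cite{NP}]\label{conj:NP}
The $\gamma$-vector of a flag homology sphere is the $f$-vector of
\begin{enumerate}
\item a simplicial complex,
\item a balanced simplicial complex,
\item a flag simplicial complex.
\end{enumerate}
\end{conjintro}

Part iii) implies part ii) by a theorem of Frohmader \cite{Fro}.
Parts i) and ii) amount to inequalities between consecutive entries, due to Kruskal--Katona and to Frankl--F\"uredi--Kalai \cite{FFK} respectively.
Up to rounding, the latter say that if an $r$-colorable complex has $\binom rk x_k^k$ faces of cardinality $k$, then $x_1\ge x_2\ge\dots\ge x_r$.

Forms of the conjecture have been verified for particular families of spheres, see \cite{NP,NPT,Ais,Vol}.
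For arbitrary flag spheres, the established upper bounds are in terms of $\gamma_1$.
Labb\'e and Nevo \cite{LN} proved that $\gamma_2\le\binom{\gamma_1}2$ and bounded the entries $\gamma_j$ with $j\ge\gamma_1-1$.
Sharp upper bounds were obtained by Zheng \cite{Zhe} for the face numbers in dimension $5$, and by Adamaszek and Hladk\'y \cite{AH} in odd dimensions when $\gamma_1$ is large.
The preprint \cite{Par} states part i) for odd-dimensional spheres. We do not use it, and the later articles \cite{CFL,NZ} list even nonnegativity as open.

Comparing $\gamma_{k+1}$ with $\gamma_k$ for $k\ge2$ is a problem of a different kind.
The entry $\gamma_k$ is an alternating sum of face numbers, all of which can be much larger than $\gamma_k$.
For instance, repeated subdivision of an edge with octahedral link makes $\gamma_1$ arbitrarily large and changes no other entry.

Throughout, homology spheres are taken over $\F$. They include all triangulated spheres and all homology spheres over $\mathbb Z$.
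Our main result is the following.

\begin{thmintro}\label{thm:main}
For every $d$ there is a constant $C$ with the following property.
Let $\Delta$ be a flag homology $(d-1)$-sphere whose $\gamma$-polynomial has degree $r$.
Then $\gamma_k=\binom rk x_k^k$ with $x_k>0$ for $1\le k\le r$, and
\[
 \gamma_{k+1}\le\binom r{k+1}x_k^k\,(x_k+C)\qquad\text{for }1\le k<r.
\]
In particular, $x_{k+1}\le x_k+C$.
\end{thmintro}

No assumption is made on the number of vertices or on the other entries.
The leading term is best possible, since the join of $r$ cycles of length $x+4$ and its suspensions have $\gamma$-polynomial $(1+xt)^r$.
Conjecture~\ref{conj:NP} predicts $C=0$. We do not prove this, and so we do not settle the conjecture in its exact form.
We come within the following distance of parts i) and ii).

\begin{corintro}\label{cor:KK}
For every $d$ there is a constant $C$ such that, for every flag homology $(d-1)$-sphere with $\gamma$-polynomial of degree $r$:
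\begin{enumerate}
\item the pair $(\gamma_k,\gamma_{k+1})$ satisfies the Kruskal--Katona inequality whenever $\max(\gamma_k,\gamma_{k+1})\ge C$,
\item some $r$-colorable complex $\Gamma$ satisfies $\gamma_k-C\gamma_k^{1-1/k}\le f_k(\Gamma)\le\gamma_k$ for $1\le k\le r$.
\end{enumerate}
\end{corintro}

Labb\'e and Nevo \cite{LN} showed that the converse of part iii) fails.
They noted the lack of a candidate characterization of $\gamma$-vectors, and asked whether flag spheres have more $\gamma$-vectors than flag polytopes.
We settle these matters to first order.
Given a set $\mathcal S$ of vectors $(a_0,\dots,a_m)$, let $\mathcal L_k(\mathcal S)$ be the set of limits of $(a_k/N^k,\dots,a_m/N^m)$ along sequences of pairs $(a,N)\in\mathcal S\times\mathbb R$ with $N\to\infty$.
The entries $a_j$ with $j<k$ may grow arbitrarily fast.

\begin{thmintro}\label{thm:limits}
Let $m=\lfloor d/2\rfloor$ and $1\le k\le m$. The set $\mathcal L_k(\mathcal S)$ is the same whether $\mathcal S$ consists of
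\begin{enumerate}
\item the $\gamma$-vectors of flag homology $(d-1)$-spheres,
\item the $\gamma$-vectors of boundaries of flag simplicial $d$-polytopes, or
\item the $f$-vectors of flag complexes of dimension less than $m$.
\end{enumerate}
\end{thmintro}

The proofs start by expressing $\gamma_k$ as the dimension of a space of arrays over a skew field, indexed by $k$-tuples of vertices (Theorem~\ref{thm:dimension}).
This step already gives $\gamma_k\ge0$.
We then show that a large ratio $\gamma_{k+1}/\gamma_k$ is always caused by a dense subcomplex of $\Delta$ (Theorem~\ref{thm:core}), to which extremal graph theory applies.

The passage from flag spheres to the homology of right-angled Coxeter groups follows Davis and Okun \cite{DO}. Its version in positive characteristic was studied by Avramidi, Okun and Schreve \cite{AOS}.
The use of squaring in characteristic two is inspired by Papadakis and Petrotou \cite{PP}.
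The equations defining our arrays are modeled on the supernatural bundles of Eisenbud and Schreyer \cite{ES}, and the entropy computation in the last section follows the approach of Chao and Yu \cite{CY} to Tur\'an's theorem.

\medskip

{\bf Outline.}
Section~\ref{sec:back} fixes notation and collects known results.
Section~\ref{sec:vanish} proves a vanishing theorem, from which Section~\ref{sec:dim} derives the formula for $\gamma_k$.
Section~\ref{sec:core} finds the dense subcomplex.
Section~\ref{sec:bounds} proves Theorem~\ref{thm:main}, Corollary~\ref{cor:KK} and Theorem~\ref{thm:limits}.

\section{Background and definitions}\label{sec:back}

\subsection{Simplicial complexes and $\gamma$-vectors}

All simplicial complexes are finite. As in \cite{LN}, $f_i$ counts the faces of \emph{cardinality} $i$.
The \emph{void} complex has no faces, not even the empty one.
A complex is \emph{flag} if its faces are the cliques of its graph. Links in a flag complex are induced subcomplexes, hence flag.
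A $(d-1)$-dimensional complex $\Delta$ is a \emph{homology sphere} if, for every face $\sigma$ including the empty face, $\lk_\Delta(\sigma)$ has the $\F$-homology of a sphere of dimension $d-1-|\sigma|$.
Its $\gamma$-vector is determined by
\begin{equation}\label{eq:gamma}
 \sum_i f_iz^i=\sum_{i=0}^{m}\gamma_i\,(z+z^2)^i(1+2z)^{d-2i},\qquad m=\lfloor d/2\rfloor,
\end{equation}
which is equivalent to the usual expansion $h(t)=\sum_i\gamma_it^i(1+t)^{d-2i}$. We set $\gamma_{m+1}=0$.
Unless otherwise stated, the constants implied by $O(\cdot)$ depend only on $d$.

\subsection{Skew fields}

A \emph{fir} is a free ideal ring. We use firs only through the next lemma.
Its first part is due to Jaikin-Zapirain \cite{JZ}, where $D_G$ is called the Hughes-free division ring. The other parts are due to Cohn, see \cite[Chapters 4 and 5]{Co1} and \cite[Chapters 2 and 7]{Co2}.

\begin{lemma}\label{lem:fields}\leavevmode
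\begin{enumerate}
\item Let $G$ be a residually torsion-free nilpotent group. There is a skew field $D_G$ containing $\F G$ and generated by it, such that the rank of any matrix over $\F G$ under any homomorphism to a skew field is at most its rank over $D_G$. For $H\le G$, the skew subfield generated by $\F H$ is $D_H$.
\item If a skew field $D$ is generated by the image of a ring $R$, then $D\otimes_RD=D$. Two such skew fields are isomorphic over $R$ if every matrix over $R$ has the same rank in both.
\item The coproduct of two skew fields over a common skew subfield is a fir. So is the tensor ring of a bimodule over a skew field.
\item A fir $S$ embeds in a skew field $Q$, obtained from $S$ by universally inverting a set of square matrices. Every homomorphism from $S$ to a skew field extends to a local subring of $Q$, with the maximal ideal as its kernel.
\end{enumerate}
\end{lemma}

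By i) and ii), automorphisms of $G$ extend to $D_G$, and $g\mapsto g^{-1}$ extends to an anti-automorphism.

\subsection{Right-angled Coxeter groups}

Let $L$ be a flag complex with vertex set $V$.
The group $W_L$ is generated by involutions $s_v$, $v\in V$, subject to $s_vs_w=s_ws_v$ for all edges $vw$.
For a face $\sigma$, the subgroup $W_\sigma$ generated by the $s_v$, $v\in\sigma$, is isomorphic to $(\mathbb Z/2)^\sigma$.
Let $G_L$ be the kernel of $W_L\to(\mathbb Z/2)^V$.
Let $P_L$ be the union of those faces of the cube $[0,1]^V$ whose set of free coordinates is a face of $L$.

\begin{lemma}\label{lem:coxeter}\leavevmode
\begin{enumerate}
\item $P_L$ has fundamental group $G_L$ and contractible universal cover. The group $W_L$ acts on this cover with one orbit of cubes for each $\sigma\in L$, and with stabilizer $W_\sigma$.
\item If $L'\subseteq L$ is induced, then $W_{L'}\le W_L$ and $G_{L'}=G_L\cap W_{L'}$.
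\item $G_L$ is residually torsion-free nilpotent.
\item If $L$ is a homology $(n-1)$-sphere, then $H^i(G_L;N)\cong H_{n-i}(G_L;N)$ for every $\F G_L$-module $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For i) and ii), see \cite{Dav}.
Identifying the endpoints of $[0,1]$ gives a local isometry from $P_L$ to the Salvetti complex of $L$. So $G_L$ embeds in a right-angled Artin group \cite{CW}, and iii) follows from \cite{DK}.
Part iv) is Poincar\'e duality for $P_L$, which is a closed $\F$-homology $n$-manifold because its vertex links are copies of $L$.
\end{proof}

\section{A vanishing theorem}\label{sec:vanish}

\begin{theorem}\label{thm:vanish}
Let $L$ be a flag homology $(n-1)$-sphere and $G=G_L$. Then $H^j(G;D_G)=0$ whenever $2j<n$.
\end{theorem}

The proof combines two lemmas on tensor squares. Unadorned tensor products are over $\F$.

\begin{lemma}\label{lem:square}
Let $M$ be a local system of $\F$-vector spaces on a connected simplicial complex $X$.
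If $H^i(X;M\otimes M)=0$ for all $i<n$, then $H^j(X;M)=0$ whenever $2j<n$.
\end{lemma}

\begin{proof}
Let $T$ exchange the factors of $M\otimes M$, and let $S$ and $\Lambda$ be the kernel and the image of $1+T$.
The map $u\mapsto u\otimes u$ identifies $M$ with $S/\Lambda$, so we have exact sequences
\[
 0\to\Lambda\to S\to M\to0,\qquad 0\to S\to M\otimes M\to\Lambda\to0.
\]
Let $2j<n$, and assume by induction that $H^i(X;M)=0$ for $i<j$.
The second sequence gives $H^0(X;S)=0$.
If $i<j$ and $H^i(X;S)=0$, then the first sequence gives $H^i(X;\Lambda)=0$, and the second gives $H^{i+1}(X;S)=0$.
Hence $H^j(X;S)=0$. It remains to lift an arbitrary $j$-cocycle $\alpha$ with values in $M$ to a cocycle with values in $S$.

Order the vertices of $X$ and view cochains as equivariant cochains on the universal cover.
Steenrod's products \cite{Ste} give cochains $c_i=\alpha\smile_i\alpha\in C^{2j-i}(X;M\otimes M)$ for $0\le i\le j$. They satisfy
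\[
 \delta c_0=0,\qquad \delta c_i=(1+T)c_{i-1},\qquad c_j(\sigma)=\alpha(\sigma)\otimes\alpha(\sigma).
\]
Put $e_0=c_0$. Given the cocycle $e_{i-1}$, whose degree is less than $n$, choose $b_{i-1}$ with $\delta b_{i-1}=e_{i-1}$ and put $e_i=c_i+(1+T)b_{i-1}$.
Then $\delta e_i=(1+T)(c_{i-1}+e_{i-1})=0$, because $(1+T)^2=0$.
The cocycle $e_j$ has values in $S$ and lifts $\alpha$.
\end{proof}

Call a residually torsion-free nilpotent group $H$ \emph{good} if $H_i(H;D_H\otimes D_H)=0$ for all $i>0$, where $h(a\otimes b)=ah^{-1}\otimes hb$.

\begin{lemma}\label{lem:good}
The group $G_L$ is good for every flag complex $L$.
\end{lemma}

\begin{proof}
We first show that a residually torsion-free nilpotent group $H$ is good if it is an amalgam $A*_CB$ or an HNN extension $A*_C$ of good groups.
In the second case let $t$ be the stable letter, so that $C$ and $tCt^{-1}$ lie in $A$.

Write $D=D_H$. Since $D$ is a left and a right vector space over $D_A$, we have $H_i(A;D\otimes D)=0$ for $i>0$. Also $H_0(A;D\otimes D)=D\otimes_{D_A}D$ by Lemma~\ref{lem:fields} ii). The same holds for $B$ and $C$.
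Put $N=D\otimes_{D_C}D$. By the Mayer--Vietoris sequence, it suffices to prove the injectivity of
\begin{align*}
 \beta&:N\to(D\otimes_{D_A}D)\oplus(D\otimes_{D_B}D), & a\otimes b&\mapsto(a\otimes b,\,a\otimes b),\qquad\text{respectively}\\
 \beta&:N\to D\otimes_{D_A}D, & a\otimes b&\mapsto a\otimes b-at^{-1}\otimes tb.
\end{align*}

For an amalgam, let $S$ be the coproduct of $D_A$ and $D_B$ over $D_C$.
For an HNN extension, let $\phi:D_C\to D_A$ be conjugation by $t$ in $D$, and let $S$ be the tensor ring generated by $D_A$ and $t$ subject to $tx=\phi(x)t$ for $x\in D_C$.
In both cases $S$ is a fir mapping to $D$. Let $Q$ be as in Lemma~\ref{lem:fields} iv), and let $\mathcal O\subseteq Q$ be a local subring to which $S\to D$ extends.
There is a natural map $\F H\to\mathcal O$; in the second case $t$ is a unit of $\mathcal O$ because its image in $D$ is nonzero.
A square matrix over $\mathcal O$ that is invertible over $D$ is invertible over $\mathcal O$.
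So the rank over $Q$ of a matrix over $\F H$ is at least its rank over $D$, and the two are equal by Lemma~\ref{lem:fields} i).
As $\F H$ generates $Q$, Lemma~\ref{lem:fields} ii) gives $Q\cong D$ over $\F H$, and hence over $S$.

It follows that every derivation $\delta:S\to N$ extends to $D$. Indeed, $s\mapsto(s,\delta s)$ is a homomorphism to the square-zero extension $D\oplus N$, and it inverts every matrix that is invertible over $D$.
If a derivation $\delta:D\to N$ vanishes on a skew subfield $D'$, then $a\otimes b\mapsto a\,\delta(b)$ is well defined on $D\otimes_{D'}D$.
Now let $\kappa=\sum_ia_i\otimes b_i\in\ker\beta$.

{\bf Case $H=A*_CB$.} The inner derivation $\iota(b)=b\otimes1-1\otimes b$ vanishes on $D_C$. So there is a derivation $\delta$ which is zero on $D_A$ and equal to $\iota$ on $D_B$.
From $\beta(\kappa)=0$ we get $\sum a_i\delta(b_i)=0$, $\sum a_i(\delta-\iota)(b_i)=0$ and $\sum a_ib_i=0$. Thus $0=\sum a_i\iota(b_i)=-\kappa$.

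{\bf Case $H=A*_C$.} There is a derivation $\delta$ which is zero on $D_A$ and has $\delta(t)=t\otimes1$.
From $\beta(\kappa)=0$ we get $0=\sum\bigl(a_i\delta(b_i)-a_it^{-1}\delta(tb_i)\bigr)=-\kappa$.

So $H$ is good. We now use induction on the number of vertices of $L$, starting from the trivial group.
For a vertex $v$, the space $P_L$ consists of two copies of $P_{L-v}$ joined by finitely many cylinders $P_{\lk_L(v)}\times[0,1]$.
The ends of each cylinder are retracts of $P_{L-v}$ by coordinate projection.
Hence $G_L$ is built from two copies of $G_{L-v}$ by one amalgam and finitely many HNN extensions, all over copies of $G_{\lk_L(v)}$.
The intermediate groups are subgroups of $G_L$, so they are residually torsion-free nilpotent, and they are good in turn.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
Applying the anti-automorphism of $D_G$ to the first factor identifies the module in Lemma~\ref{lem:good} with the tensor square of the left module $D_G$.
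By Lemma~\ref{lem:coxeter} iv), its cohomology vanishes in degrees less than $n$.
Apply Lemma~\ref{lem:square} to a triangulation of $P_L$.
\end{proof}

\section{The $\gamma$-numbers as dimensions}\label{sec:dim}

From now on, $\Delta$ is a flag homology $(d-1)$-sphere with vertex set $V$, and $m=\lfloor d/2\rfloor$.

\subsection{Regular arrangements}

\begin{definition}
An \emph{arrangement} is a finite-dimensional vector space $E$ over a skew field of characteristic two, with subspaces $E_v$ for $v\in V$.
For $\sigma\subseteq V$, put $E_\sigma=\bigcap_{v\in\sigma}E_v$, with $E_\emptyset=E$.
Let $C(E,\sigma)$ be the chain complex whose term of degree $j$ is $\bigoplus E_\tau$, over all $\tau\supseteq\sigma$ with $|\tau\setminus\sigma|=j$. Its boundary is the sum of the inclusions $E_\tau\to E_{\tau\setminus v}$, $v\in\tau\setminus\sigma$. Denote its homology by $H_j(E,\sigma)$.
The arrangement is \emph{$d$-regular} if $E_\sigma=0$ for $|\sigma|>d$, and $H_j(E,\sigma)=0$ for $2j+|\sigma|<d$.
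\end{definition}

\begin{lemma}\label{lem:exists}
There is a nonzero $d$-regular arrangement with $\dim E_\sigma=2^{-|\sigma|}\dim E$ for $\sigma\in\Delta$, and $E_\sigma=0$ for $\sigma\notin\Delta$.
\end{lemma}

\begin{proof}
Put $W=W_\Delta$, $G=G_\Delta$, $D=D_G$ and $M=\F W\otimes_{\F G}D$.
This is a left $W$-module and a finite-dimensional right $D$-vector space.
For a face $\sigma$, put $y_\sigma=\prod_{v\in\sigma}y_v$, where $y_v=1+s_v$.
Since $W_\sigma$ acts freely on $W/G$, the module $M$ is free over $\F W_\sigma$. Therefore
\[
 M^{W_\sigma}=y_\sigma M,\qquad \ker y_\sigma=\sum_{v\in\sigma}y_vM,\qquad \dim y_\sigma M=2^{-|\sigma|}\dim M.
\]
Let $E$ be the dual of $M$ over $D$, and let $E_v$ be the annihilator of $y_vM$.
Composition with $y_\sigma$ identifies the dual of $y_\sigma M$ with $E_\sigma$.
If $v$ and $w$ are distinct and not adjacent, then $g=(s_vs_w)^2$ is a nontrivial element of $G$, so $g-1$ is invertible on $M$.
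As $g$ fixes every element of $E_v\cap E_w$, this intersection is zero. This proves the claims about dimensions.

Fix a face $\sigma$ and let $L=\lk_\Delta(\sigma)$.
The $W_L$-module $y_\sigma M$ is the direct sum of the $G_L$-submodules $y_\sigma w\otimes D$, where $w$ runs over representatives of $W_\sigma\backslash W/G$.
Conjugation by $w$ extends to $D$, so each summand is isomorphic to $D$, and hence to a direct sum of copies of $D_{G_L}$.
Since $P_L$ is finite, Theorem~\ref{thm:vanish} gives $H^j(G_L;y_\sigma M)=0$ for $2j<d-|\sigma|$.
By the Hochschild--Serre spectral sequence, $H^j(W_L;y_\sigma M)=0$ in the same range.

The module $y_\sigma M$ is free over each cube stabilizer in Lemma~\ref{lem:coxeter} i).
So its cohomology is computed by the complex
\[
 \Hom_{W_L}\bigl(C_*(\widetilde P_L),y_\sigma M\bigr)=\bigoplus_{\tau\in L}y_{\sigma\cup\tau}M,
\]
whose coboundary from $\tau$ to $\tau\cup v$ is multiplication by $y_v$.
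The dual of this complex is $C(E,\sigma)$.
\end{proof}

After adjoining a central indeterminate to the skew field, we can fix distinct nonzero central scalars $\alpha_w$, $w\in V$.
The \emph{derived arrangement} of a $d$-regular arrangement $E$ is
\[
 E'=\Bigl\{(u_w)\in\bigoplus_{w\in V}E_w:\ \sum_w\alpha_w^eu_w=0\text{ for }0\le e<d\Bigr\},\qquad
 E'_v=\{(u_w)\in E':\ u_w\in E_v\text{ for all }w\}.
\]
We record dimensions in the polynomial $A_E(x)=\sum_\sigma\dim(E_\sigma)\,x^{|\sigma|}$.

\begin{lemma}\label{lem:derived}
Let $E$ be $d$-regular, with $A_E(x)=\sum_{0\le i\le d/2}a_i(x^2+2x)^i(1+x)^{d-2i}$. Then
\[
 A_{E'}(x)=\sum_{1\le i\le d/2}2i\,a_i\,(x^2+2x)^{i-1}(1+x)^{d-2i},
\]
and $E'$ is $(d-2)$-regular. In particular, $E'=0$ if $d\le1$.
\end{lemma}

\begin{proof}
The space $E'_\sigma$ is the kernel of a map $\bigoplus_wE_{\sigma\cup w}\to E_\sigma^d$, which we claim is onto.
By the vanishing of $H_0$, the space $E_\sigma$ is spanned by the $E_\tau$ with $\tau\supseteq\sigma$ and $|\tau|=d$.
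For such $\tau$, the map $\bigoplus_{w\in\tau}E_\tau\to E_\tau^d$ is given by an invertible Vandermonde matrix. This proves the claim.
Hence
\[
 \dim E'_\sigma=\sum_{w\notin\sigma}\dim E_{\sigma\cup w}+(|\sigma|-d)\dim E_\sigma,
\]
that is, $A_{E'}=(1+x)\frac{\partial}{\partial x}A_E-d\,A_E$. This is the stated formula.
Its degree is at most $d-2$, so $E'_\sigma=0$ for $|\sigma|>d-2$.

The claim also gives an exact sequence of chain complexes
\[
 0\to C(E',\sigma)\to\bigoplus_{w\in V}C^w\to C(E,\sigma)^d\to0,\qquad C^w=\bigoplus_{\tau\supseteq\sigma}E_{\tau\cup w}.
\]
If $w\in\sigma$, then $C^w=C(E,\sigma)$. Otherwise $C^w$ is the cone of an identity map, so it is acyclic.
We obtain exact sequences $H_{j+1}(E,\sigma)^d\to H_j(E',\sigma)\to H_j(E,\sigma)^{|\sigma|}$, whose outer terms vanish for $2j+|\sigma|<d-2$.
\end{proof}

\subsection{Arrays}

Fix $E$ as in Lemma~\ref{lem:exists}, and \emph{normalize all dimensions so that $\dim E=1$}.
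The \emph{support} of a tuple or multiset of vertices is the set of vertices occurring in it.

\begin{definition}
A \emph{$k$-array} is a function $\varphi:V^k\to E$ whose value at a tuple with support $\sigma$ lies in $E_\sigma$.
Its \emph{slice} $\varphi^{j,w}$ is the $(k-1)$-array obtained by fixing the vertex in position $j$ to be $w$.
For $k\le m+1$, let $Z_k$ be the space of $k$-arrays satisfying
\begin{equation}\label{eq:balance}
 \sum_{w\in V}\alpha_w^e\,\varphi^{j,w}=0\qquad\text{for }1\le j\le k\text{ and }0\le e<d-2j+2.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:dimension}
For $0\le k\le m+1$, we have $\dim Z_k=k!\,2^{-k}\gamma_k$.
In particular $\gamma_k\ge0$, and $\gamma_k=0$ implies $\gamma_{k+1}=0$ for $k\le m$.
\end{theorem}

\begin{proof}
The space $Z_k$ is obtained from $E$ by deriving $k$ times, with parameters $d,d-2,\dots,d-2k+2$.
Substituting $z=x/2$ in \eqref{eq:gamma} shows that Lemma~\ref{lem:derived} applies to $E$ with $a_i=\gamma_i/4^i$.
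After $k$ steps, the value of the polynomial at $x=0$ is $2^kk!\,a_k$.
The last claim holds because the slices in position $k+1$ of an element of $Z_{k+1}$ lie in $Z_k$.
\end{proof}

\begin{corollary}\label{cor:count}
Let $K$ be a subcomplex of $\Delta$ and $1\le k\le m+1$.
The elements of $Z_k$ that vanish outside the orderings of faces of $K$ of cardinality $k$ form a space of dimension at least $k!\,2^{-k}\bigl(f_k(K)-2df_{k-1}(K)\bigr)$. Hence
\[
 f_k(K)\le\gamma_k+2d\,f_{k-1}(K).
\]
\end{corollary}

\begin{proof}
The arrays vanishing outside these orderings form a space of dimension $k!\,2^{-k}f_k(K)$.
For each of the $k$ positions and each of the $(k-1)!\,f_{k-1}(K)$ ordered faces of cardinality $k-1$, condition \eqref{eq:balance} imposes at most $d$ equations. Each has values in a space of dimension $2^{-(k-1)}$.
\end{proof}

\section{Dense subcomplexes}\label{sec:core}

The next theorem says that, outside a subcomplex with large degrees, $\gamma_{k+1}$ grows only linearly with $\gamma_k$.
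The entries $\gamma_j$ with $j<k$ do not appear in its error terms.

\begin{theorem}\label{thm:core}
Let $1\le k<m$ and $\lambda\ge4d^2$. There is a subcomplex $K$ of $\Delta$, either void or pure with facets of cardinality $k+1$, such that:
\begin{enumerate}
\item each face of $K$ of cardinality $j\le k$ lies in at least $\lambda/2$ faces of $K$ of cardinality $j+1$,
\item $f_k(K)\le\gamma_k+O(\gamma_k/\lambda)$ and $f_1(K)=O(\gamma_k/\lambda^{k-1})$,
\item $\gamma_{k+1}-f_{k+1}(K)\le3\lambda\bigl(\gamma_k-f_k(K)\bigr)+O(\gamma_k)$.
\end{enumerate}
\end{theorem}

We first define $K$. Start with all multisets of cardinality $k$ or $k+1$ whose support is a face of $\Delta$.
As long as some remaining $k$-multiset is contained in at most $\lambda$ remaining $(k+1)$-multisets, delete it together with those.
Let $\mu_1,\mu_2,\dots,\mu_q$ be the deleted $k$-multisets, in order.
Let $K$ be generated by the remaining $(k+1)$-multisets without repeated vertices.

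For a space $X$ of arrays, let $\partial_jX$ be the span of the slices in position $j$ of its elements.
Let $X_w$ be the subspace of arrays with all values in $E_w$, and put $s(X)=\sum_{w\in V}\dim X_w$.
If $X$ consists of $k$-arrays, let $X^\circ$ be the subspace of arrays vanishing at all orderings of $\mu_1,\dots,\mu_q$, and put $\rho(X)=\dim X/X^\circ$.
The function $\rho$ is monotone in $X$ and does not change when the positions are permuted.

\begin{lemma}\label{lem:core}
The complex $K$ satisfies parts i) and ii) of Theorem~\ref{thm:core}, and it contains the support of every remaining multiset. Moreover,
\[
 \rho(Z_k)\le k!\,2^{-k}\bigl(\gamma_k-f_k(K)\bigr)+O(\gamma_k/\lambda),\qquad \dim\partial_j(Z_k^\circ)=O(\gamma_k/\lambda)\quad\text{for }1\le j\le k.
\]
\end{lemma}

\begin{proof}
Every $k$-submultiset of a remaining $(k+1)$-multiset remains.
Every remaining $k$-multiset has more than $\lambda-k\ge\lambda/2$ remaining extensions by a vertex outside its support. This gives i).
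It also allows us to replace repeated vertices by new ones, one at a time, so the support of every remaining multiset lies in a facet of $K$.

By i), $f_{j}(K)\le2(j+1)f_{j+1}(K)/\lambda$ for $j\le k$.
In particular $2df_{k-1}(K)\le f_k(K)/2$, so $f_k(K)\le2\gamma_k$ by Corollary~\ref{cor:count}.
Hence $f_j(K)=O(\gamma_k/\lambda^{k-j})$ for $j\le k$.
Corollary~\ref{cor:count} now gives ii) and the bound on $\rho(Z_k)$.
Finally, an array in $\partial_j(Z_k^\circ)$ vanishes outside the $O(\gamma_k/\lambda)$ tuples of length $k-1$ with support in $K$.
\end{proof}

The equations \eqref{eq:balance} are not symmetric in the positions, so $\partial_jZ_{k+1}$ need not lie in $Z_k$ for $j\le k$.
The next lemma repairs this at a small cost. The subspace $M$ in its proof is chosen as in a Harder--Narasimhan filtration.

\begin{lemma}\label{lem:slices}
There is a subspace $Y\subseteq Z_{k+1}$ of codimension at most $\lambda\rho(Z_k)$ such that
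\[
 \rho(\partial_jY)\le\rho(Z_k)+O(\gamma_k/\lambda)\qquad\text{for }1\le j\le k+1.
\]
\end{lemma}

\begin{proof}
Among the subspaces $M$ with $Z_k^\circ\subseteq M\subseteq Z_k$, choose one that maximizes $s(M)-\lambda\dim M$.
Let $Y$ consist of the elements of $Z_{k+1}$ all of whose slices in position $k+1$ lie in $M$.
Taking these slices embeds $Z_{k+1}/Y$ in $\bigoplus_w(Z_k)_w/M_w$. By maximality,
\[
 \dim Z_{k+1}/Y\le s(Z_k)-s(M)\le\lambda\dim Z_k/M\le\lambda\rho(Z_k).
\]
Since $\partial_{k+1}Y\subseteq Z_k$, it remains to treat a position $j\le k$.

Put $X=\partial_jM$ and $X^0=\partial_j(Z_k^\circ)$. We claim that
\begin{equation}\label{eq:slope}
 s(X)\ge\lambda(\dim X-\dim X^0).
\end{equation}
Enumerate the vertices as $v_1,v_2,\dots$, and let $X^i=X^{i-1}+\{\varphi^{j,v_i}:\varphi\in M\}$. The last of these spaces is $X$.
Let $N$ be the kernel of the surjection $M\to X^i/X^{i-1}$ given by $\varphi\mapsto\varphi^{j,v_i}$.
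It contains $Z_k^\circ$, and $M_w/N_w$ embeds in $X^i_w/X^{i-1}_w$ for each $w$. By maximality again,
\[
 s(X^i)-s(X^{i-1})\ge s(M)-s(N)\ge\lambda\dim M/N=\lambda\dim X^i/X^{i-1}.
\]
Summing over $i$ proves \eqref{eq:slope}.

Let $P$ be the space of $k$-arrays $\varphi$ with $\varphi^{j,w}\in X_w$ for all $w$. It has dimension $s(X)$.
Since $X$ is spanned by slices of elements of $Z_k$, the elements of $P$ satisfy \eqref{eq:balance} in every position other than $j$.
In position $j$ there are at most $d$ equations, with values in $X$. Thus
\begin{equation}\label{eq:codim}
 \dim P/(P\cap Z_k)\le d\dim X.
\end{equation}
By \eqref{eq:slope}, \eqref{eq:codim} and Lemma~\ref{lem:core},
\[
 (\lambda-d)\dim X\le\dim Z_k+\lambda\dim X^0=O(\gamma_k).
\]
So $\dim X=O(\gamma_k/\lambda)$, and \eqref{eq:codim} gives $\rho(P)\le\rho(Z_k)+O(\gamma_k/\lambda)$.

Let $\varphi\in Y$ and $v,w\in V$. Fixing the last vertex of $\varphi^{j,v}$ to be $w$ gives $(\varphi^{k+1,w})^{j,v}$. This array lies in $X_w$, because $\varphi^{k+1,w}\in M_w$.
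So, after the last position is moved to position $j$, the space $\partial_jY$ is contained in $P$. Hence $\rho(\partial_jY)\le\rho(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
By Lemma~\ref{lem:core}, only iii) is left. Let $Y$ be as in Lemma~\ref{lem:slices}.
For a space $X$ of $k$-arrays or of $(k+1)$-arrays, let $X^{(i)}$ be the subspace of arrays vanishing at every tuple whose multiset contains one of $\mu_1,\dots,\mu_i$.

Let $\varphi\in Y^{(i-1)}$. Then $\varphi^{j,w}\in(\partial_jY)^{(i-1)}$ for all $j$ and $w$.
There are at most $\lambda$ vertices $w$ such that the multiset $\mu_i+w$ was deleted together with $\mu_i$.
If $\varphi^{j,w}\in(\partial_jY)^{(i)}$ for these $w$ and all $j$, then $\varphi\in Y^{(i)}$. Therefore
\[
 \dim Y^{(i-1)}/Y^{(i)}\le\lambda\sum_{j=1}^{k+1}\dim(\partial_jY)^{(i-1)}/(\partial_jY)^{(i)}.
\]
Summing over $i$, we get $\dim Y/Y^{(q)}\le\lambda\sum_j\rho(\partial_jY)$.

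The arrays in $Y^{(q)}$ vanish outside the tuples with support in $K$. Only $O(\gamma_k)$ of these tuples have a repeated vertex.
Together with Lemma~\ref{lem:slices}, this gives
\[
 \dim Z_{k+1}\le(k+1)!\,2^{-k-1}f_{k+1}(K)+(k+2)\lambda\rho(Z_k)+O(\gamma_k).
\]
We have $\rho(Z_k)\ge0$ and $k+2\le\frac32(k+1)$. So iii) follows from Theorem~\ref{thm:dimension} and the bound on $\rho(Z_k)$ in Lemma~\ref{lem:core}.
\end{proof}

\section{Bounds on consecutive entries and limits of $\gamma$-vectors}\label{sec:bounds}

\subsection{Upper bound on $\gamma_{k+1}$}

We need the following known form of supersaturation.

\begin{lemma}\label{lem:super}
Fix a probability distribution on the vertices of a finite graph. Let $t_i$ be the probability that $i$ independent random vertices are pairwise adjacent.
Then $t_2\le1-1/\ell+\ell^{\ell}\,t_{\ell+1}$ for all $\ell\ge2$.
\end{lemma}

\begin{proof}
Suppose that $t_2=1-1/\ell+\varepsilon$ with $\varepsilon>0$.
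The Moon--Moser bound \cite[Theorem 1]{LS}, applied to blow-ups of the graph, states that $t_{\ell+1}\ge\prod_{i=1}^{\ell}\bigl(1-i(1-t_2)\bigr)$.
The last factor is $\ell\varepsilon$, and each of the others is at least $1/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The entries $\gamma_1,\dots,\gamma_r$ are positive by Theorem~\ref{thm:dimension}.
Fix $1\le k<r$, write $x=x_k$, and define $\lambda$ by $3\lambda=\frac{r-k}{k+1}x$.
We must show that
\begin{equation}\label{eq:goal}
 \gamma_{k+1}\le3\lambda\gamma_k+O(\gamma_k).
\end{equation}

Suppose first that $x$ is bounded in terms of $d$, so that $\gamma_k=O(1)$.
Apply Theorem~\ref{thm:core} with a large constant in place of $\lambda$.
By i) and ii), $K$ is void, and iii) gives $\gamma_{k+1}=O(\gamma_k)$.

So assume that $x$ is large, and let $K$ be given by Theorem~\ref{thm:core} for our $\lambda$.
By iii), inequality \eqref{eq:goal} follows from
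\begin{equation}\label{eq:goalK}
 (k+1)f_{k+1}(K)\le\bigl((r-k)x+O(1)\bigr)f_k(K).
\end{equation}
We may assume that $K$ is not void. Its vertex set $U$ has size $O(x)$ by ii).
Since $\gamma_{r+1}=0$, Corollary~\ref{cor:count} shows that the graph of $\Delta$ has $O(x^r)$ cliques of size $r+1$ inside $U$.

Let $(X_1,\dots,X_{k+1})$ be a uniformly random ordered facet of $K$.
By i), each ordered face of cardinality $j$ extends to an ordered facet in at least $(\lambda/2)^{k+1-j}$ and at most $|U|^{k+1-j}$ ways.
Hence, conditionally on any values of $X_1,\dots,X_{j-1}$, each value of $X_j$ has probability $O(1/x)$.
Define $y_j$ by
\[
 \log y_j=\mathrm H(X_j\mid X_1,\dots,X_{j-1}),
\]
where $\mathrm H$ denotes entropy.

Fix $j\le k$ and put $\ell=r-j+1$.
Conditionally on $\tau=(X_1,\dots,X_{j-1})$, the vertices $X_j$ and $X_{j+1}$ are adjacent and have the same law. Let $t_i(\tau)$ be the numbers in Lemma~\ref{lem:super} for this law on the graph of $\Delta$.
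The conditional joint law of $(X_j,X_{j+1})$ is supported on a set of measure $t_2(\tau)$ for the product of its marginals. So their mutual information is at least $-\log t_2(\tau)$.
Averaging over $\tau$ and using Jensen's inequality, we obtain
\[
 y_{j+1}/y_j\le\mathbb E\,t_2(\tau)\le1-1/\ell+\ell^\ell\,\mathbb E\,t_{\ell+1}(\tau).
\]
If $\ell+1$ samples from the conditional law are pairwise adjacent, then together with $\tau$ they form an ordered clique of size $r+1$ in $U$.
Each such clique occurs with probability $O(x^{-r-1})$, so $\mathbb E\,t_{\ell+1}(\tau)=O(1/x)$. Thus
\[
 \frac{y_{j+1}}{r-j}\le\bigl(1+O(1/x)\bigr)\frac{y_j}{r-j+1}\qquad\text{for }1\le j\le k.
\]
By the chain rule and ii),
\[
 y_1\cdots y_k\le k!\,f_k(K)\le\bigl(1+O(1/x)\bigr)\,r(r-1)\cdots(r-k+1)\,x^k.
\]
The last two displays give $y_{k+1}\le(r-k)x+O(1)$.
Finally, $(k+1)!\,f_{k+1}(K)=y_1\cdots y_{k+1}\le k!\,f_k(K)\,y_{k+1}$, which proves \eqref{eq:goalK}.
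\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KK}]
i) There is nothing to prove unless $1\le k<r$.
By Theorem~\ref{thm:main}, if $\gamma_{k+1}$ is large then so is $\gamma_k$.
As $\gamma_k\to\infty$, the Kruskal--Katona upper bound for $\gamma_{k+1}$ is
\[
 (1+o(1))\frac{(k!\,\gamma_k)^{1/k}}{k+1}\,\gamma_k\ \ge\ (1+o(1))\frac{r-k+1}{k+1}\,x_k\gamma_k.
\]
This eventually exceeds the bound $\frac{r-k}{k+1}(x_k+C)\gamma_k$ of Theorem~\ref{thm:main}.

ii) Put $n_k=\lfloor\min(x_1,\dots,x_k)\rfloor$. Then $n_1\ge\dots\ge n_r$, and $x_k-O(1)\le n_k\le x_k$ by Theorem~\ref{thm:main}.
Take $r$ color classes, each with vertices numbered $1,\dots,n_1$.
Let the faces of $\Gamma$ of cardinality $k$ be the sets of $k$ vertices with distinct colors and with numbers at most $n_k$.
This is a simplicial complex, and $f_k(\Gamma)=\binom rkn_k^k$.
\end{proof}

\subsection{Limits of $\gamma$-vectors}

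\begin{proof}[Proof of Theorem~\ref{thm:limits}]
Denote the three limit sets by $\mathcal L^{\rm sph}$, $\mathcal L^{\rm pol}$ and $\mathcal L^{\rm flag}$.
They are closed, by a diagonal argument, and $\mathcal L^{\rm pol}\subseteq\mathcal L^{\rm sph}$.

{\bf The inclusion $\mathcal L^{\rm sph}\subseteq\mathcal L^{\rm flag}$.}
Consider a sequence of flag homology $(d-1)$-spheres along which $\gamma_j/N^j$ converges for $k\le j\le m$. Implied constants may now depend on the limits.
Fix $\varepsilon>0$. For $k\le j<m$, let $K_j$ be given by Theorem~\ref{thm:core} with index $j$ and $\lambda=\varepsilon N$.
Let $\Gamma$ be the subcomplex of $\Delta$ induced on the union of the vertex sets of the $K_j$.

By ii), $\Gamma$ has at most $C_\varepsilon N$ vertices, for some constant $C_\varepsilon$.
So Corollary~\ref{cor:count} gives $f_j(\Gamma)\le\gamma_j+o(N^j)$ for $k\le j\le m+1$.
By iii), $f_j(\Gamma)\ge\gamma_j-O(\varepsilon N^j)$ for $k<j\le m$.

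Since $f_{m+1}(\Gamma)=o(N^{m+1})$, the graph removal lemma \cite{EFR} allows us to destroy all cliques of size $m+1$ by deleting $o(N^2)$ edges.
The resulting flag complex has dimension less than $m$, and each $f_j$ has changed by $o(N^j)$.
If now $f_k<\gamma_k$, add disjoint simplices on $k$ vertices until equality holds.
We obtain flag complexes with $|f_j-\gamma_j|\le O(\varepsilon N^j)+o(N^j)$ for $k\le j\le m$. Now let $\varepsilon\to0$.

{\bf The inclusion $\mathcal L^{\rm flag}\subseteq\mathcal L^{\rm pol}$.}
Suspension preserves the $\gamma$-vector, so assume that $d=2m$.
Let $\Gamma$ be a flag complex of dimension less than $m$.
By Gale's evenness condition, a large cyclic $2m$-polytope has disjoint edges $e_v$, one for each vertex $v$ of $\Gamma$, such that any $m$ or fewer of them span a face.
The faces $\bigcup_{v\in\sigma}e_v$, for $\sigma\in\Gamma$, generate a flag subcomplex $K$ of its boundary.

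Perform stellar subdivisions at all faces of positive dimension outside $K$, in order of decreasing dimension.
The faces of the result are the unions of a face $\tau\in K$ with a chain of faces outside $K$ that contain $\tau$.
So the result is the boundary of a flag polytope, in which $K$ is induced.

Now subdivide each edge $e_v$ into a path with $n$ new vertices. Edge subdivisions preserve flagness and polytopality.
There are $f_j(\Gamma)n^j$ faces consisting of $j$ new vertices on distinct paths. There are $O(n^{j-1})$ other faces of cardinality $j$, with a constant depending on $\Gamma$.
Since $\gamma_j-f_j$ is a linear combination of $f_0,\dots,f_{j-1}$, we get $\gamma_j/n^j\to f_j(\Gamma)$.
Taking $N=nN_0$ shows that $\bigl(f_j(\Gamma)/N_0^j\bigr)_{k\le j\le m}$ lies in $\mathcal L^{\rm pol}$ for every $\Gamma$ and every $N_0>0$.
The inclusion follows because $\mathcal L^{\rm pol}$ is closed.
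\end{proof}

\end{document}
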